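# The maximal size of $L$-functions attached to characters of large order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Granville and Soundararajan conjectured a formula, exact up to $o(1)$, for the largest and smallest values of a family of $L$-functions at $s=1$. We prove this formula, with the predicted constant, for the characters of order $k$ modulo almost every prime $q\equiv1\pmod k$, where $k$ may be as large as a fixed power of $q$. In the same families we prove Montgomery's conjecture for $1/2<\sigma<1$ with its predicted constant, and we determine the maximum of twisted automorphic $L$-functions at $s=1$. We also remove the factor $2$ from Littlewood's bounds for all characters of order at most $q^{1/4-\epsilon}$ modulo almost every prime $q$. The proofs use the extended Riemann hypothesis, for which proofs have recently been announced.

## Introduction and statement of results

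The size of $L(1,\chi)$ governs class numbers of abelian fields, and its maximal order has been in question since the work of Littlewood [14]. Under the Riemann hypothesis for $L(s,\chi)$, his method gives $|L(1,\chi)|\le(2e^\gamma+o(1))\log_2q$ for nonprincipal $\chi$ modulo $q$. Here $\log_j$ is the $j$-fold iterated logarithm. The largest values known are only half this size.

Montgomery and Vaughan [17] proposed to decide between these two bounds by means of random Euler products. Granville and Soundararajan ([5] and [6]) showed that such products describe the frequency of large values in a wide range, and Lamzouri [11] extended this to many other families. If the model remains valid to the end of the range, then for prime $q$
$$\max_{\chi\ne\chi_0}|L(1,\chi)|=e^\gamma\big(\log_2q+\log_3q+C+o(1)\big),\tag{1}$$
where
$$C=1+\int_0^1\log I_0(t)\frac{dt}{t^2}+\int_1^\infty(\log I_0(t)-t)\frac{dt}{t^2}=-0.0885\ldots$$
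and $I_0$ is the modified Bessel function. The same formula should hold for $1/|L(1,\chi)|$, with $6e^\gamma/\pi^2$ in place of $e^\gamma$. This is the conjecture made in [6] for $\zeta(1+it)$, transposed to characters. In (1), $q$ enters as the number of members of the family. For $1/2<\sigma<1$ the corresponding order of magnitude was conjectured by Montgomery [16], and the constant was predicted by Lamzouri [12].

Progress has been on the lower bounds. Aistleitner, Mahatab and Munsch [1] for $\zeta$, and the same authors with Peyrot [2] for characters, obtained the lower bound in (1) with a constant smaller than $C$. Dong, Yang, Zhao and Zhou [4] obtained the term $\log_3q$ for $1/|L(1,\chi)|$ and almost all primes $q$. Lamzouri [13] gives conditional lower bounds for characters of fixed order. We know of no family in the literature, of size a power of the conductor, in which both halves of the conjecture have been proved.

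We prove both halves for the families
$$\mathcal X_k(q)=\{\chi \bmod q:\ \chi\text{ has order }k\},\qquad q\in\mathcal P(k,Q)=\{Q<q\le2Q:\ q\text{ prime},\ q\equiv1\ (\mathrm{mod}\ k)\}.$$
Each family has $\varphi(k)$ members. For prime $k$, they give all the nontrivial factors of the zeta function of the cyclic field of degree $k$ and conductor $q$.

**ERH.** *The nontrivial zeros of the $L$-function of every finite order Hecke character of a number field lie on $\operatorname{Re}s=1/2$.*

Following Alpöge's announcement for Dirichlet $L$-functions and work of OpenAI, a proof of ERH is given in Liu's preprint [15, Corollary 1.2]. We have not checked that proof, so we list ERH as a hypothesis. Granting it, our results are unconditional.

We begin with a general class of Euler products. Fix $1/2<\sigma\le1$, $d\ge1$ and complex numbers $b(p^j)$ satisfying:

**Condition 1.** $|b(p^j)|\le d$ for all primes $p$ and all $j\ge1$.

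**Condition 2.** $\sum_{x/2<p\le x}|b(p)|^2\gg x/\log x$ for large $x$.

Fix $A\ge2$ and put $z=(\log Q)^A$. For points $x_p$ of the unit circle define
$$g_p(x_p)=\operatorname{Re}\sum_{j\ge1}\frac{b(p^j)x_p^j}{jp^{j\sigma}},\qquad Y(x)=\sum_{p\le z}g_p(x_p).$$
We write $Y(\chi)$ when $x_p=\chi(p)$. Let the $X_p$ be independent and uniformly distributed on the circle, and put
$$H(\kappa)=\log\mathbb E\,e^{\kappa Y(X)},\qquad H^*(V)=\sup_{\kappa\ge0}\big(\kappa V-H(\kappa)\big).$$
In Theorems 1–4, $Q$ is large and
$$\exp\big(\sqrt{\log Q}\big)\le k\le Q^{c},\tag{2}$$
where $c>0$ depends only on $\sigma$ and the constants in Conditions 1 and 2. *Almost all $q$* means all $q\in\mathcal P(k,Q)$ apart from a proportion $O(\exp(-(\log k)^{1/3}))$.

**Theorem 1.** *Assume ERH, Conditions 1 and 2, and (2). Let $N_q(V)$ be the number of $\chi\in\mathcal X_k(q)$ with $Y(\chi)\ge V$. There is a constant $K$ such that, for almost all $q$ and every $V\ge0$,*
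$$k\exp\big(-H^*(V)-K(\log k)^{2/3}\big)\le N_q(V)\le k\exp\big(-H^*(V)+K(\log k)^{2/3}\big),\tag{3}$$
*where the lower bound is asserted whenever it is at least $1$. Moreover*
$$\max_{\chi\in\mathcal X_k(q)}Y(\chi)=\min_{\kappa>0}\frac{\log k+H(\kappa)}{\kappa}+O\left(\frac{(\log k)^{2/3}}{(\log k\log_2k)^\sigma}\right),\tag{4}$$
*and the minimum is attained at some $\kappa\asymp(\log k\log_2k)^\sigma$.*

Thus a single family follows the random model until it runs out of characters. Our main application is the following.

**Theorem 2.** *Assume ERH and (2), with $c>0$ a suitable absolute constant. For almost all $q$,*
$$\max_{\chi\in\mathcal X_k(q)}|L(1,\chi)|=e^\gamma\left(\log_2k+\log_3k+C+O\Big(\frac{\log_3k}{\log_2k}\Big)\right).$$
*Furthermore, for fixed $\epsilon>0$ and uniformly in $\frac34\log_2k\le\tau\le\log_2k+\log_3k+C-\epsilon$, the proportion of $\chi\in\mathcal X_k(q)$ with $|L(1,\chi)|>e^\gamma\tau$ is*
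$$\exp\left(-\frac{e^{\tau-C}}{\tau}\Big(1+O\Big(\frac1\tau\Big)\Big)\right).$$
*Both statements also hold with $\zeta(2)/|L(1,\chi)|$ in place of $|L(1,\chi)|$.*

Inside the strip we obtain the constant predicted in [12], in every direction.

**Theorem 3.** *Fix $1/2<\sigma<1$ and a real $\theta$, and put $G_\sigma=\int_0^\infty t^{-1-1/\sigma}\log I_0(t)\,dt$. Assume ERH and (2). For almost all $q$,*
$$\max_{\chi\in\mathcal X_k(q)}\operatorname{Re}\big(e^{-i\theta}\log L(\sigma,\chi)\big)=\left(\frac{G_\sigma^{\,\sigma}}{\sigma^{2\sigma}(1-\sigma)^{1-\sigma}}+o(1)\right)\frac{(\log k)^{1-\sigma}}{(\log_2k)^\sigma}.$$

Next let $\pi$ be a unitary cuspidal automorphic representation of $GL(d)/\mathbb Q$ whose local roots satisfy $|\alpha_i(p)|\le1$. Put $a(p)=\sum_i\alpha_i(p)$. Suppose that the $|a(p)|$ are equidistributed, in natural density, with respect to a measure $\psi$, and that
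$$N=\int t\,d\psi(t)>0.\qquad\text{Put }M=\int t\log t\,d\psi(t).$$
Every symmetric power of a non-CM holomorphic newform of weight at least $2$ has these properties, by Deligne's bound, Newton and Thorne [18], and the Sato–Tate law.

**Theorem 4.** *Assume ERH and (2), and put $y_1=\log k\log_2k$. For almost all $q$,*
$$\max_{\chi\in\mathcal X_k(q)}|L(1,\pi\otimes\chi)|=\left(1+\frac{NC+M-N\log N+o(1)}{\log y_1}\right)\prod_{p\le y_1}\max_{|x|=1}\prod_{i=1}^d\Big|1-\frac{\alpha_i(p)x}{p}\Big|^{-1}.$$

No Riemann hypothesis for $\pi$ is needed here. The constant is the one predicted by the tail formula of [11, Theorem 4].

If we give up the exact constants, we can treat all orders at once, in an explicit range.

**Theorem 5.** *Assume ERH. Fix $1/2<\sigma\le1$ and $0<\alpha<(2\sigma-1)/(4\sigma)$. There is $\delta>0$ such that, for all but $O(Q^{1-\delta})$ primes $q\in(Q,2Q]$, every nonprincipal $\chi \bmod q$ of order at most $Q^\alpha$ satisfies*
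$$\max\Big(|L(1,\chi)|,\frac{\zeta(2)}{|L(1,\chi)|}\Big)\le e^\gamma\big(\log_2q+\log_3q+O(1)\big)\quad\text{if }\sigma=1,$$
$$|\log L(\sigma,\chi)|\ll\frac{(\log q)^{1-\sigma}}{(\log_2q)^\sigma}\quad\text{if }\sigma<1.$$

*Remark.* We do not prove (1) for the full group of characters modulo $q$, nor its analogue for $\zeta(1+it)$. Our arithmetic input, Lemma 2.1, is empty once $k>\sqrt Q$.

Orthogonality modulo a single $q$ controls products of small primes only up to size $q$, whereas the largest values involve products of size about $k^{\log_2k}$. We therefore average over $q$ using Kummer fields, as Hooley [8] did for Artin's conjecture. The resulting error terms are nearly insensitive to the size of the product. It remains to approximate very high moments by trigonometric polynomials with small coefficient sums. For this we adapt the truncated exponentials of Harper [7] and Radziwiłł–Soundararajan [19]. We pass to individual $q$ by a truncated second moment, as is standard for Derrida's random energy model [3]. As in [11], no complex moments are needed.

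## 1. Moments of almost independent Euler products

Implied constants may depend on $\sigma$ and on the constants in Conditions 1 and 2. Let $m_p=\max g_p$. The derivative of $g_p(e^{i\phi})$ is at most $4dp^{-\sigma}$ in absolute value. Integrating over an arc of length $2/\lambda$ around a maximum gives
$$\frac{e^{\kappa m_p}}{9\lambda}\le\mathbb E\,e^{\kappa g_p(X_p)}\le e^{\kappa m_p}\qquad\text{for }\lambda\ge\max(1,4d\kappa p^{-\sigma}).\tag{1.1}$$
Put
$$I(\kappa)=\kappa H'(\kappa)-H(\kappa)=\int_0^\kappa sH''(s)\,ds.$$
If $V=H'(\kappa)$, then $H^*(V)=I(\kappa)$ and $(H^*)'(V)=\kappa$.

**Lemma 1.1.** *We have $H''(\kappa)\ll1$ for $\kappa\ge0$. If $\kappa\ge2$ and $x=\kappa^{1/\sigma}$, then $\kappa^2H''(\kappa)\ll x/\log x$. If moreover $\kappa$ is large and $x\le z$, then $I(\kappa)\asymp x/\log x$.*

*Proof.* $H''(\kappa)$ is the sum over $p\le z$ of the variance of $g_p$ under the law with density proportional to $e^{\kappa g_p}$. Each variance is $O(p^{-2\sigma})$. This proves the first claim, and shows that the primes $p>x$ contribute $O(x/\log x)$ to $\kappa^2H''(\kappa)$.

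For $p\le x$, (1.1) shows that the event $\kappa(m_p-g_p)>u$ has probability $O(e^{-u}x/p)$ under this law. These primes therefore contribute $\ll\sum_{p\le x}\log^2(ex/p)\ll x/\log x$.

Integration gives the upper bound for $I(\kappa)$. For the lower bound, take $x/2<p\le x$ and $0\le s\le\kappa$. The density proportional to $e^{sg_p}$ is then $\asymp1$, so the variance is $\gg|b(p)|^2\kappa^{-2}$. Now apply Condition 2. ∎

For the rest of this section, $y$ is large, $n=y/\log y$, and $y\le z\le e^n$. Let $\mathbb T$ be the product of the unit circles indexed by $p\le z$, and let $\nu\in\{1,2\}$. For a Fourier series $F=\sum_vc_vx^v$ on $\mathbb T^\nu$ put
$$\|F\|=\sum_v|c_v|,\qquad\|F\|_*=\sum_v|c_v|\,2^{|v|_1/4},$$
where $|v|_1$ is the sum of the absolute values of the entries of $v$. Both norms are submultiplicative, and $\|g_p\|_*\ll p^{-\sigma}$.

Call a random point $\xi=(\xi_i)_{i\le\nu}$ of $\mathbb T^\nu$ *$D$-balanced* if $|\mathbb E\,\xi^v|\le e^{-Dn}$ for every $v\neq0$ whose entries are at most $y^3$ in absolute value. In this case
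$$|\mathbb E\,F(\xi)-c_0|\le e^{-Dn}\|F\|+2^{-y^3/4}\|F\|_*.\tag{1.2}$$

Let $\eta=(2\sigma-1)/4$. For $j\ge1$ let $\mathcal B_j$ be the set of primes $p\le z$ in $(2^{j-1}y,2^jy]$, and define
$$U_j=y^\sigma\sum_{p\in\mathcal B_j}g_p,\qquad\mathcal G=\{x\in\mathbb T:\ |U_j(x)|\le B2^{-\eta j}n\text{ for all }j\}.$$

**Proposition 1.2.** *There are constants $B$ and $D$, depending only on $\sigma$ and $d$, with the following property. If $\xi$ is $D$-balanced, then $\operatorname{Prob}(\xi_i\notin\mathcal G)\le e^{-n}$ for each $i$, and uniformly for $0\le\kappa\le y^\sigma$,*
$$\mathbb E\prod_{i\le\nu}\mathbf 1_{\mathcal G}(\xi_i)\,e^{\kappa Y(\xi_i)-H(\kappa)}=1+O(e^{-n}).$$

*Proof.* We choose $B$, then a constant $B'$, then $D$, each large in terms of the previous ones. The constants $C_1,C_2,C_3$ below do not depend on these choices.

**Step 1. The complement of $\mathcal G$.** Since $|\mathcal B_j|\ll2^jn$, we have
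$$\|U_j\|_*\ll2^{j/2}n,\qquad v_j:=\sum_{p\in\mathcal B_j}y^{2\sigma}\|g_p\|^2\ll2^{-4\eta j}n.$$
The $g_p(X_p)$ are independent with mean zero. Hoeffding's inequality gives
$$\mathbb E\,e^{tU_j(X)}\le e^{t^2v_j/2},\qquad\mathbb E\,U_j(X)^{2r}\le(4rv_j)^r.\tag{1.3}$$
Only indices with $2^j\le z$ occur, and there are at most $2n$ of them. Take $r=\lceil Bn/j\rceil$ and $F=(2^{\eta j}U_j/(Bn))^{2r}$. For large $B$,
$$\mathbb E\,F(X)\le2^{-2\eta jr}\le4^{-\eta Bn},\qquad\|F\|_*\le4^{jr}\le e^{(2B+2)n}.$$
Now apply (1.2) and Markov's inequality, and sum over $j$. This gives
$$\operatorname{Prob}(\xi_i\notin\mathcal G)\le e^{-\eta Bn}.\tag{1.4}$$

**Step 2. Small primes.** Let $p\le y$, $f=e^{\kappa g_p}$ and $\lambda=4d(y/p)^\sigma$. By Cauchy–Schwarz, Parseval and (1.1),
$$\|f\|\le\max f+2\max|f'|\le3\lambda\max f\le27\lambda^2\,\mathbb E f(X_p).$$
We have $\sum_{p\le y}\log(ey/p)\ll n$, and $\mathbb E\,e^{\kappa g_p(X_p)}\ge1$ for all $p$ by Jensen's inequality. Hence the function $F_0=\exp(\kappa\sum_{p\le y}g_p-H(\kappa))$ satisfies
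$$\|F_0\|\le e^{C_1n}.$$
Submultiplicativity also gives $\|F_0\|_*\le e^{O(y^2)}$.

**Step 3. Large primes.** Define
$$G(w)=\exp\Big(\kappa y^{-\sigma}\sum_jw^jU_j\Big)=\sum_{r\ge0}G_rw^r,\qquad P=\sum_{r\le R}G_r,\qquad R=\lceil B'n\rceil.$$
Then $e^{\kappa Y-H(\kappa)}=F_0G(1)$, and
$$\|P\|_*\le2^R\exp\Big(\sum_j2^{-j}\|U_j\|_*\Big)\le2^Re^{O(n)}.$$
Put $\rho=2^{\eta/2}$. On $\mathcal G$ we have $|G(w)|\le e^{C_2Bn}$ for $|w|\le\rho$. By Cauchy's estimate,
$$|G(1)-P|\ll\rho^{-R}e^{C_2Bn}\quad\text{on }\mathcal G.\tag{1.5}$$
At the point $X$, (1.3) gives $\mathbb E|G(w)|^2\le\exp(2\sum_j\rho^{2j}v_j)\le e^{C_3n}$ for $|w|=\rho$. Thus $\mathbb E\,G_r^2\le\rho^{-2r}e^{C_3n}$, and so, at $X$,
$$\mathbb E\,P^2\ll e^{C_3n},\qquad\mathbb E|G(1)-P|\ll\rho^{-R}e^{C_3n}.\tag{1.6}$$

**Step 4. Conclusion.** Let $F(\xi)=\prod_{i\le\nu}F_0(\xi_i)P(\xi_i)$. By (1.2) and (1.6), $\mathbb E\prod_iP(\xi_i)^2\ll e^{2C_3n}$. By Cauchy–Schwarz and (1.4), the event that some $\xi_i\notin\mathcal G$ therefore contributes
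$$\ll e^{(2C_1+C_3-\eta B/2)n}\le e^{-n}$$
to $\mathbb E|F(\xi)|$, if $B$ is large.

Outside this event, (1.5) shows that $F(\xi)$ differs from $\prod_ie^{\kappa Y(\xi_i)-H(\kappa)}$ by $O(\rho^{-R}e^{2(C_1+C_2B)n})$. This is $O(e^{-n})$ if $B'$ is large. So the expectation in the proposition equals $\mathbb E\,F(\xi)+O(e^{-n})$.

If $D$ is large, (1.2) gives $\mathbb E\,F(\xi)=(\mathbb E\,F_0(X)P(X))^\nu+O(e^{-n})$. Finally $\mathbb E\,F_0G(1)=1$ at $X$, so (1.6) gives $\mathbb E\,F_0(X)P(X)=1+O(e^{-n})$. ∎

## 2. Characters of order $k$: Proof of Theorem 1

**Lemma 2.1.** *Assume ERH. Let $2\le k\le Q$ and $\log Q\le z\le Q$, and let $m=\prod_{p\le z}p^{v_p}$ with $v_p\in\mathbb Z$. Suppose that for some $p$ either $k\nmid2v_p$ or $|v_p|=1$. Then*
$$\sum_{q\in\mathcal P(k,Q)}\ \sum_{\chi\in\mathcal X_k(q)}\chi(m)\ll kz\sqrt Q.$$
*If $k\le Q^{1/8}$, the number of pairs $(q,\chi)$ in this sum is $\asymp Q/\log Q$.*

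*Proof.* Let $E=\mathbb Q(e^{2\pi i/k})$. We first show that $m$ is not a $k$-th power in $E$. Otherwise its positive $k$-th root $\mu$ lies in $E$. Then $\mathbb Q(\mu)$ is real and normal, so the conjugates of $\mu$ lie in $\{\pm\mu\}$. Hence $\mu^2\in\mathbb Q$, and $k\mid2v_p$ for every $p$. This contradicts the hypothesis if $k\ge3$. If $k=2$, then $E=\mathbb Q$ and every $v_p$ is even, which is again a contradiction.

Each $q\in\mathcal P(k,Q)$ splits into $\varphi(k)$ primes $\mathfrak q$ of $E$. Their power residue symbols $a\mapsto(a/\mathfrak q)_k$ are exactly the members of $\mathcal X_k(q)$. Our sum is thus the sum of $\omega(\mathfrak q)=(m/\mathfrak q)_k$ over the ideals $\mathfrak q$ whose norm is a prime in $(Q,2Q]$.

By Kummer theory and Artin reciprocity, $\omega$ is a nontrivial Hecke character of order dividing $k$, unramified outside $km$. By Hensel's lemma, a local unit above $\ell$ that is congruent to $1$ modulo $\ell k^2$ is a $k$-th power. So the conductor $\mathfrak f$ of $\omega$ divides $k^3\prod_{p\le z}p$. The discriminant of $E$ satisfies $|D_E|\le k^{\varphi(k)}$.

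Under ERH, the prime number theorem [9, Theorem 5.15] gives
$$\sum_{N\mathfrak a\le x}\Lambda_E(\mathfrak a)\omega(\mathfrak a)\ll\sqrt x\,(\log x)\big(\log(|D_E|N\mathfrak f)+\varphi(k)\log x\big),$$
with an absolute implied constant. For the trivial character the same holds with the main term $x$ added. Ideals whose norm is not prime contribute $O(k\sqrt x)$. Both claims follow by partial summation. ∎

*Proof of Theorem 1.* Take $y=C_0\log k\log_2k$ and $n=y/\log y\sim C_0\log k$. By Lemma 1.1 we may fix $C_0$ so large that
$$n\ge2\log k,\qquad I(y^\sigma/4)\ge2\log k.\tag{2.1}$$
Let $c=\min(1/8,1/(4DC_0))$. By (2), we have $y\le z\le e^n$, $k>2y^3$ and $Q^{-1/4}\le e^{-Dn}$.

Choose the pair $(q,\chi)$ uniformly at random, so that $q$ is uniform in $\mathcal P(k,Q)$. Identify $\chi$ with $(\chi(p))_{p\le z}\in\mathbb T$. By Lemma 2.1, $\chi$ is $D$-balanced.

Call $a\in(\mathbb Z/k\mathbb Z)^*$ *special* if $k\mid2(i+aj)$ for some $(i,j)\ne(0,0)$ with $|i|,|j|\le y^3$. There are $O(y^9)$ special $a$. Since $\chi(m)\chi^a(m')=\chi(m\,m'^{\,a})$, Lemma 2.1 shows that $(\chi,\chi^a)$ is $D$-balanced for every other $a$.

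Put $h=n^{-1/3}$ and $W=C_4n^{2/3}$, with $C_4$ a large constant. Let $\mathcal K$ be the set of powers of $1+h$ in $[1,y^\sigma/2]$, and let $\kappa_1$ be its largest element. For $\kappa\in\mathcal K$ define
$$w(\chi)=\mathbf 1_{\mathcal G}(\chi)e^{\kappa Y(\chi)-H(\kappa)},\qquad w'(\chi)=w(\chi)\mathbf 1_{\kappa|Y(\chi)-H'(\kappa)|\le W}.$$
Let $Z_\kappa(q)$ and $Z'_\kappa(q)$ be the averages of $w$ and $w'$ over $\mathcal X_k(q)$.

Proposition 1.2 gives $\mathbb E Z_\kappa=1+O(e^{-n})$. Applying it at $\kappa(1\pm h)$ and using Lemma 1.1, we get
$$\mathbb E(Z_\kappa-Z'_\kappa)\ll\sum_\pm e^{H(\kappa\pm h\kappa)-H(\kappa)\mp h\kappa H'(\kappa)-hW}\ll e^{O(h^2n)-hW}\le e^{-n^{1/3}}.$$
For the second moment, we use $w'\le w$ and Proposition 1.2 when $a$ is not special, and $w'\le e^{I(\kappa)+W}$ when it is. This gives
$$\mathbb E\,Z_\kappa'^2=\frac1{\varphi(k)}\sum_a\mathbb E\,w'(\chi)w'(\chi^a)\le1+O\Big(e^{-n}+\frac{y^9}{\varphi(k)}e^{I(\kappa)+W}\Big).$$
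Hence $\mathbb E(Z'_\kappa-1)^2\ll e^{-n^{1/3}}$ whenever $I(\kappa)\le\log k-2W$.

We have $|\mathcal K|\ll n$ and $\varphi(k)e^{-n}\le1/k$. By Markov's inequality, almost all $q$ therefore have the following properties.

1. Every $\chi\in\mathcal X_k(q)$ lies in $\mathcal G$.
2. $Z_\kappa(q)\le e^{n^{1/3}}$ for all $\kappa\in\mathcal K$.
3. $Z'_\kappa(q)\ge1/2$ for all $\kappa\in\mathcal K$ with $I(\kappa)\le\log k-2W$.

Fix such a $q$.

**The upper bound.** Properties 1 and 2 give
$$N_q(V)\le k\exp\big(H(\kappa)-\kappa V+n^{1/3}\big)\qquad(\kappa\in\mathcal K).$$
If $V\ge H'(\kappa_1)$, this and (2.1) give $N_q(V)=0$. If $V\le H'(1)$, then $H^*(V)\ll1$ and there is nothing to prove. Otherwise $V=H'(s)$ with $1<s<\kappa_1$. Choose $\kappa\in\mathcal K$ within $hs$ of $s$. Lemma 1.1 gives $\kappa V-H(\kappa)=H^*(V)+O(h^2n)$, as required.

**The lower bound.** Suppose that $H^*(V)\le\log k-K(\log k)^{2/3}$. Put $\Delta(\kappa)=\kappa(H'(\kappa)-V)$, so that
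$$I(\kappa)\le H^*(V)+\Delta(\kappa).$$
We have $\Delta(1)<W$, and $\Delta(\kappa_1)>W$ by (2.1). Let $\kappa$ be the first element of $\mathcal K$ with $\Delta(\kappa)\ge W$, and let $\kappa^-$ be its predecessor. Then
$$\Delta(\kappa)=(1+h)\Delta(\kappa^-)+\kappa\big(H'(\kappa)-H'(\kappa^-)\big)\le2W+O(hn).$$
So $I(\kappa)\le H^*(V)+O(n^{2/3})$, and property 3 applies if $K$ is large. Every $\chi$ with $w'(\chi)\ne0$ satisfies $Y(\chi)\ge H'(\kappa)-W/\kappa\ge V$. Therefore
$$N_q(V)\ge\tfrac12\varphi(k)e^{-I(\kappa)-W}.$$
Since $\varphi(k)\gg k/\log k$, this proves (3).

**The maximum.** The derivative of $(\log k+H(\kappa))/\kappa$ is $(I(\kappa)-\log k)/\kappa^2$. So the minimum $V_k$ in (4) occurs where $I(\kappa)=\log k$. At that point $V_k=H'(\kappa)$ and $H^*(V_k)=\log k$.

By Lemma 1.1, $\kappa\asymp y^\sigma$ whenever $\frac12\log k\le I(\kappa)\le2\log k$. So $H^*$ has derivative $\asymp y^\sigma$ in the corresponding range of $V$. Applying (3) at $V=V_k\pm K'n^{2/3}y^{-\sigma}$, with $K'$ large, gives (4). ∎

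## 3. Extreme values of Dirichlet $L$-functions: Proof of Theorems 2 and 3

Take $A=10/(2\sigma-1)$. Under ERH, a nonprincipal $\chi\bmod q$ satisfies $\sum_{m\le x}\Lambda(m)\chi(m)\ll\sqrt x\log^2(qx)$. For $Q<q\le 2Q$, partial summation gives
$$\log L(\sigma,\chi)=-\sum_{p\le z}\log\Big(1-\frac{\chi(p)}{p^\sigma}\Big)+O\big((\log Q)^{-3}\big).\tag{3.1}$$
Put $y_1=\log k\log_2k$. For $\kappa\ll y_1^\sigma$, including the primes $p>z$ changes $H(\kappa)$ by $O(\kappa^2z^{1-2\sigma})=O(1)$.

*Proof of Theorem 2.* Take $\sigma=1$ and $b(p^j)=1$. By [11, Proposition 1.2], for large $\kappa\ll y_1$,
$$\frac{H(\kappa)}\kappa=\log_2\kappa+\gamma+\frac{C-1}{\log\kappa}+O\Big(\frac1{\log^2\kappa}\Big).\tag{3.2}$$
For $\kappa=\lambda y_1$ with $\lambda\asymp1$, this gives
$$\frac{\log k+H(\kappa)}{\kappa}=\log_2y_1+\gamma+\frac{1/\lambda+\log\lambda+C-1}{\log y_1}+O\Big(\frac{\log_3k}{(\log_2k)^2}\Big).$$
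The minimum of $1/\lambda+\log\lambda$ is $1$. The formula for the maximum follows from (4) and (3.1) on exponentiating.

Next let $V=\gamma+\log\tau+O((\log Q)^{-3})$ and $\kappa=e^{\tau-s}$, with $|s-C|\le1$. By (3.2),
$$\kappa V-H(\kappa)=\frac{e^{\tau-s}}\tau\big(s-C+1+O(1/\tau)\big).$$
The main term has a strict maximum at $s=C$, and the left side is concave in $\kappa$. Hence
$$H^*(V)=\frac{e^{\tau-C}}\tau\big(1+O(1/\tau)\big).$$
In the stated range of $\tau$ this is at most $(e^{-\epsilon}+o(1))\log k$, and $(\log k)^{2/3}\ll e^\tau/\tau^2$. The formula for the proportion now follows from (3) and (3.1).

For small values take $b(p^j)=-1$. Then $m_p$ changes from $-\log(1-1/p)$ to $\log(1+1/p)$. For either sign, $\log\mathbb E\,e^{\kappa g_p(X_p)}$ equals $\kappa m_p+O(\log\kappa)$ when $p\le\sqrt\kappa$, by (1.1). It equals $\log I_0(\kappa/p)+O(\kappa/p^2)$ when $p>\sqrt\kappa$. So $H(\kappa)$ changes by $-\kappa\log\zeta(2)+O(\sqrt\kappa)$, and the same argument applies with $\gamma-\log\zeta(2)$ in place of $\gamma$. ∎

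*Proof of Theorem 3.* Take $b(p^j)=e^{-i\theta}$. For $\kappa\asymp y_1^\sigma$, the prime number theorem gives
$$H(\kappa)=\sum_p\log I_0\Big(\frac\kappa{p^\sigma}\Big)+O(\kappa)=(G_\sigma+o(1))\frac{\kappa^{1/\sigma}}{\log\kappa}.$$
With $\kappa=(\lambda y_1)^\sigma$ and $\lambda\asymp1$, we get
$$\frac{\log k+H(\kappa)}\kappa=\frac{\log k}{y_1^\sigma}\Big(\lambda^{-\sigma}+\frac{G_\sigma}\sigma\lambda^{1-\sigma}+o(1)\Big).$$
The main term in the bracket is smallest at $\lambda=\sigma^2/((1-\sigma)G_\sigma)$, where it equals $\lambda^{-\sigma}/(1-\sigma)$. Now use (4) and (3.1). ∎

## 4. Twists of automorphic $L$-functions: Proof of Theorem 4

Take $\sigma=1$ and $b(p^j)=\sum_i\alpha_i(p)^j$. Condition 1 is clear, and Condition 2 holds because $N>0$.

Apply the density theorem of Kowalski and Michel [10, Theorem 2] to the twists of $\pi$ by primitive characters of prime conductor in $(Q,2Q]$, treating each parity separately. For $\beta\ge3/4$ and $T\ge2$, it bounds the total number of their zeros in $\operatorname{Re}s\ge\beta$, $|\operatorname{Im}s|\le T$ by $O(T^{c_\pi}Q^{c_\pi(1-\beta)})$, for some $c_\pi\ge1$.

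Put $\eta_0=1/(8c_\pi)$. Then all but $O(Q^{1/4})$ of these twists have no zero in $\operatorname{Re}s\ge1-\eta_0$, $|\operatorname{Im}s|\le z+3$. The exceptions affect a negligible proportion of $\mathcal P(k,Q)$. For the other twists, the Borel–Carathéodory theorem and Perron's formula, applied as in [11, Lemmas 4.2 and 4.3], give
$$\log|L(1,\pi\otimes\chi)|=Y(\chi)+O\big(z^{-\eta_0/2}\log Q\big).$$
With $A=8/\eta_0$, the error is $O((\log Q)^{-3})$.

It remains to estimate $H(\kappa)-\kappa\sum_{p\le\kappa}m_p$ for $\kappa\asymp y_1$. Fix a small $\epsilon>0$. By (1.1), the primes $p\le\epsilon\kappa$ contribute $O(\epsilon\log(1/\epsilon)\,\kappa/\log\kappa)$. The primes $p>\kappa/\epsilon$ contribute $O(\epsilon\kappa/\log\kappa)$. Each remaining prime contributes
$$\log I_0\Big(\frac{\kappa|a(p)|}p\Big)-\mathbf 1_{p\le\kappa}\frac{\kappa|a(p)|}p+O_\epsilon\Big(\frac1\kappa\Big).$$
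We sum this using the equidistribution of the $|a(p)|$ and then let $\epsilon\to0$. Since
$$\int_0^\infty\Big(\log I_0\Big(\frac tu\Big)-\mathbf 1_{u\le1}\frac tu\Big)du=t(C-1+\log t),$$
we obtain
$$H(\kappa)=\kappa\sum_{p\le\kappa}m_p+\big(N(C-1)+M+o(1)\big)\frac\kappa{\log\kappa}.$$
For $\kappa=\lambda y_1$ with $\lambda\asymp1$, it follows that
$$\frac{\log k+H(\kappa)}\kappa=\sum_{p\le y_1}m_p+\frac{1/\lambda+N\log\lambda+N(C-1)+M+o(1)}{\log y_1}.$$
The minimum of $1/\lambda+N\log\lambda$ is $N-N\log N$. The theorem follows from (4). ∎

## 5. Characters of order up to $q^{1/4}$: Proof of Theorem 5

Choose $\beta\in(1-\sigma,1/2)$ and $a>0$ such that
$$(1-2\beta)a>\alpha,\qquad2\alpha+2\beta a<\tfrac12.\tag{5.1}$$
Such a choice exists. Indeed, at $\beta=1-\sigma$ and $a=\alpha/(2\sigma-1)$, the first condition is an equality and the second reads $2\alpha\sigma/(2\sigma-1)<1/2$. So it suffices to increase $\beta$ and $a$ slightly.

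In this section let $y=\log Q\log_2Q$. Keep $z$ as in (3.1), and define the blocks $\mathcal B_j$ as in Section 1. For each nonempty block put
$$S_j(\chi)=\sum_{p\in\mathcal B_j}\chi(p)\Big(\frac{2^{j-1}y}p\Big)^\sigma,\qquad r=\Big\lceil\frac{a\log Q}{j\log2}\Big\rceil,\qquad T_j=2^j\lceil C_5\log Q\rceil.$$
For a large constant $C_5$ we have $|\mathcal B_j|\le T_j$ and $er\le2^{-j}T_j$. Also $Q^a\le2^{jr}\le Q^az$.

Expand $|S_j(\chi)|^{2r}$ as a sum over $2r$-tuples of primes. A tuple in which no prime occurs exactly once contains at most $r$ distinct primes. There are at most $\binom{T_j}r r^{2r}\le(erT_j)^r$ such tuples. Lemma 2.1 applies to all the others. Hence, for $2\le k\le Q^\alpha$,
$$\sum_{q\in\mathcal P(k,Q)}\ \sum_{\chi\in\mathcal X_k(q)}|S_j(\chi)|^{2r}\ll Q(erT_j)^r+T_j^{2r}kz\sqrt Q.$$
The number of pairs $(q,\chi)$ with $|S_j(\chi)|>2^{-\beta j}T_j$ is therefore
$$\ll Q\,2^{-(1-2\beta)jr}+2^{2\beta jr}kz\sqrt Q\ll Q^{1-(1-2\beta)a}+kz^2Q^{1/2+2\beta a}.$$
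Sum this over $k\le Q^\alpha$ and over the $O(\log_2Q)$ blocks. By (5.1), the total is $O(Q^{1-\delta})$ for some $\delta>0$.

For each remaining prime $q$, every nonprincipal $\chi$ of order at most $Q^\alpha$ satisfies
$$\sum_{y<p\le z}\frac{\chi(p)}{p^\sigma}\ll\frac{\log Q}{y^\sigma}\sum_{j\ge1}2^{(1-\sigma-\beta)j}\ll\frac{y^{1-\sigma}}{\log y}.$$
The higher powers of these primes contribute $O(y^{1-2\sigma})$. So (3.1) gives
$$\log L(\sigma,\chi)=-\sum_{p\le y}\log\Big(1-\frac{\chi(p)}{p^\sigma}\Big)+O\Big(\frac{y^{1-\sigma}}{\log y}\Big).$$
If $\sigma<1$, the sum is itself $O(y^{1-\sigma}/\log y)$, which is the required bound. If $\sigma=1$, Mertens' theorem gives
$$\prod_{p\le y}\Big(1-\frac1p\Big)^{-1}=e^\gamma\log y+O(1),\qquad\zeta(2)\prod_{p\le y}\Big(1+\frac1p\Big)=e^\gamma\log y+O(1).$$
Since $\log y=\log_2q+\log_3q+o(1)$, the theorem follows. ∎
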